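\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,latexsym}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Wave breaking in the whole weakly dispersive range]
{Height bounds and wave breaking for Whitham-type equations in the whole weakly dispersive range}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove an Oleinik-type inequality and a height bound for every classical solution of the Whitham equation and of the fractional KdV equation with $-1<\alpha<0$. Every finite time singularity of these equations is therefore a wave breaking. We obtain breaking criteria that hold on open sets of data, together with the asymptotic breaking time, in this whole range. For the Whitham equation, a wave of given shape breaks once its height exceeds a threshold independent of its length. We also construct global weak solutions for $L^2$ data.
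\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\partial_tu+u\partial_xu+k*\partial_xu=0,\qquad u(0,x)=\phi(x),\quad x\in\R,
\end{equation}
for a real even kernel $k$ that may be as singular as $|x|^{-s}$ with $0<s<1$, so that the dispersive term has order at most $s$.

The model case is the fractional KdV (fKdV) equation
\begin{equation}\label{fKdV}
\partial_tu+u\partial_xu-|D|^\alpha\partial_xu=0,\qquad -1<\alpha<0,
\end{equation}
where $k$ is a multiple of $|x|^{-s}$ and $s=1+\alpha$. The endpoint $\alpha=-1$ is, up to a sign that plays no role here, the Burgers-Hilbert equation \cite{BH}
\begin{equation}\label{BH}
\partial_tu+u\partial_xu-\cH u=0,\qquad \cH u=\mathrm{p.v.}\,\frac1{\pi x}*u.
\end{equation}
The Whitham equation \cite{Whi}
\begin{equation}\label{Whit}
\partial_tu+u\partial_xu+K*\partial_xu=0,\qquad
K(x)=\frac1{2\pi}\int_\R e^{\mathrm{i}x\xi}\sqrt{\frac{\tanh\xi}{\xi}}\,\diff\xi,
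\end{equation}
is of the form \eqref{eq} with $s=\frac12$.

When $k=0$, the slope of a nonzero localized solution blows up at the time $(-\inf\phi')^{-1}$, while the maximum principle keeps its height bounded. This is wave breaking. Dispersion destroys the maximum principle, so for \eqref{eq} one has to prove both that a singularity forms and that the height stays bounded.

We recall what is known. Bounded kernels were treated in \cite{NS,CE}; see \cite{CYY} for a recent refinement. Castro, C\'ordoba and Gancedo \cite{CCG} showed that solutions of \eqref{fKdV} can lose regularity in finite time for every $-1\le\alpha<0$, but their argument gives no bound on the height. Wave breaking was proved by Hur and Tao \cite{HT} and Hur \cite{Hur} for \eqref{Whit} and for $-1<\alpha<-\frac13$. Saut and Wang \cite{SW} gave a simpler proof, with weaker hypotheses, for \eqref{BH}, for \eqref{Whit} and for $-1<\alpha<-\frac25$. They also raised the possibility of reaching $\alpha=0$ and asked whether global weak solutions exist. In 2026 Botelho, Nguyen and Roy \cite{BNR} reduced the hypotheses of \cite{SW} to a single inequality, still for $\alpha<-\frac25$, and Ftaka and Nguyen \cite{FN} did the same for \eqref{BH}.

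Self-similar breaking solutions were constructed by Yang \cite{Yang} for \eqref{BH}, and by Oh and Pasqualotto \cite{OP} for \eqref{Whit} and for all $-1\le\alpha<0$. The data in \cite{OP} form an open set when $\alpha<-\frac13$, but have positive codimension when $-\frac13\le\alpha<0$. In the latter range dispersion is no longer negligible at the scale of a generic Burgers singularity, and as far as we know no open set of breaking data had been found.

For $0<s<1$, the results above control the height only for the particular solutions that they follow up to the singularity. We prove a height bound for \emph{all} solutions and all $0<s<1$, in terms of the conserved $L^2$ norm. Thus a solution can only cease to exist by breaking. Read backward in time, the same estimates give breaking criteria, two of which involve no derivative of $\phi$. They allow us to extend the fKdV theorems of \cite{SW,BNR}, with the two-sided bound on the breaking time, to $-1<\alpha<0$. They also give new criteria for \eqref{Whit} and \eqref{BH}, and global weak solutions.

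Two ideas are borrowed. The first is the Riccati inequality for a weighted average $J$ of the slope, due to Castro, C\'ordoba and Gancedo \cite{CCG}; see also \cite{DDL}. The second is the passage from a one-sided H\"older estimate to a height bound and, by time reversal, to a lifespan bound. M\ae hlen and Xue \cite{MX} carried this out under the assumption $k'\in L^1$, which excludes the three equations above. Our main task is to prove the one-sided estimate. A bound on $J$ does not directly give it: the weight needs a slowly decaying tail to absorb the dispersion, and a steep descent in that tail can then hide a steep ascent at the center. A compactly supported weight does not have this defect, but its average $\widetilde J$ does not satisfy a closed inequality. The new observation is that $\widetilde J+\beta\chi(J)$ does, for a convex function $\chi$ that is only logarithmic at $-\infty$.

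\section{The main results}

We assume that $k\in C^2(\R\setminus\{0\})$ is real and even, and that for some $s\in(0,1)$ and $A>0$
\begin{equation}\label{K}
|k^{(j)}(y)|\le A|y|^{-s-j},\qquad y\neq0,\quad j=0,1,2.
\end{equation}
This holds for \eqref{fKdV} with $s=1+\alpha$, and for \eqref{Whit} with $s=\frac12$ by Lemma \ref{le:EW} below. Unless otherwise stated, the positive constants $c,C,C_0,\dots$ depend only on $s$ and $A$. The term $k*\partial_xv$ is understood as
\begin{equation}\label{L}
\cL v(x)=\int_\R k'(y)\,[v(x-y)-v(x)]\,\diff y.
\end{equation}
The operator $\cL$ maps $H^1$ to $L^2$, is skew-symmetric and commutes with translations. We write $|v|_{C^{0,s}}=\sup_{x\ne y}|v(x)-v(y)|/|x-y|^s$.

We use the standard local theory (see \cite{Kato} and \cite[Sections 3--5]{SW}), which also covers \eqref{BH}. For $\phi\in H^n(\R)$, $n=2$ or $3$, there is a unique maximal solution $u\in C([0,T);H^n)\cap C^1([0,T);H^{n-1})$. Its $L^2$ norm is conserved, and
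\begin{equation}\label{energy}
\frac{\diff}{\diff t}\|\partial_x^nu\|_{L^2}^2\le(2n+1)\,m(t)\|\partial_x^nu\|_{L^2}^2,
\qquad m(t):=-\inf_{x\in\R}\partial_xu(t,x).
\end{equation}
Hence the lifespan $T$ does not depend on $n$, and
\begin{equation}\label{cont}
T<\infty\quad\Longrightarrow\quad\int_0^Tm(t)\,\diff t=\infty.
\end{equation}
By \emph{wave breaking} we mean that $T<\infty$ and
\begin{equation}\label{def}
\sup_{0\le t<T}\|u(t)\|_{L^\infty}<\infty,\qquad
\liminf_{t\to T-}\ \inf_{x\in\R}\partial_xu(t,x)=-\infty.
\end{equation}
The definition in \cite{SW,BNR} has a limit in place of the lower limit. Theorem \ref{th:time} gives the limit in the range $s<\frac35$ of those papers; our other statements give the lower limit only.

Throughout, $E=\|\phi\|_{L^2}$. Our central result requires no condition on the size or shape of the data.

\begin{theorem}[A priori bounds]\label{th:main}
Assume \eqref{K} and let $\phi\in H^2(\R)$. For $0<t<T$, $x\in\R$ and $h>0$, the solution of \eqref{eq} satisfies
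\begin{align}
u(t,x+h)-u(t,x)&\le C\Big(\frac ht+h^{1-s}\log\big(2+Eh^{s-\frac32}\big)\Big),\label{Ol}\\
\|u(t)\|_{L^\infty}&\le C\Big(E^{\frac23}t^{-\frac13}+E^{\frac{2-2s}{3-2s}}\Big).\label{height}
\end{align}
In particular, either $T=\infty$ or wave breaking occurs at time $T$.
\end{theorem}

\begin{theorem}[Breaking criteria]\label{th:crit}
Assume \eqref{K}. There is a constant $C_0$ such that, for $\phi\in H^2(\R)\setminus\{0\}$, each of the following conditions implies wave breaking for \eqref{eq}, with the stated bound on $T$.
\begin{enumerate}
\item[(i)] $\|\phi\|_{L^\infty}\ge C_0E^{\frac{2-2s}{3-2s}}$. Then $T\le C_0E^2\|\phi\|_{L^\infty}^{-3}$.
\item[(ii)] $\phi(x)-\phi(x+h)\ge C_0h^{1-s}\log(2+Eh^{s-\frac32})$ for some $x\in\R$ and $h>0$. Then $T\le C_0h\,[\phi(x)-\phi(x+h)]^{-1}$.
\item[(iii)] $(\inf_\R\phi')^2\ge C_0|\phi'|_{C^{0,s}}$. Then $T\le C_0(-\inf_\R\phi')^{-1}$.
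\end{enumerate}
\end{theorem}

With one more derivative on the data, we can locate the breaking time.

\begin{theorem}[Breaking time]\label{th:time}
Assume \eqref{K}. Set $\kappa=1$ if $s<\frac35$ and $\kappa=2$ otherwise. There is a constant $C_*$ such that, if $\delta\in(0,1]$ and $\phi\in H^3(\R)\setminus\{0\}$ satisfy
\begin{equation}\label{hyp}
\delta^\kappa\big(\inf_\R\phi'\big)^2\ge C_*\|\phi'\|_{L^\infty}^{1-\frac{2s}3}\|\phi'''\|_{L^2}^{\frac{2s}3},
\end{equation}
then wave breaking occurs for \eqref{eq}, and
\begin{equation}\label{time}
\frac1{1+\delta}<\big(-\inf_\R\phi'\big)\,T<1+\delta.
\end{equation}
If $s<\frac35$, then moreover $\inf_x\partial_xu(t,x)\to-\infty$ as $t\to T-$.
\end{theorem}

\begin{remark}
Theorem \ref{th:time} applies to \eqref{fKdV} for every $-1<\alpha<0$. By Young's inequality, the product of norms in \eqref{hyp} is at most $\|\phi'\|_{L^\infty}+\|\phi'\|_{L^\infty}^{1/3}\|\phi'''\|_{L^2}^{2/3}$. So, up to the value of the constant, \eqref{hyp} follows from the first hypothesis of \cite[Theorem 2.3 or 2.4]{SW}. For $\alpha<-\frac25$ it is, again up to the constant, the condition of \cite{BNR}. Unlike those papers, we do not compute the constants.
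\end{remark}

\begin{remark}
If $\psi\in H^2\setminus\{0\}$, then $\lambda\psi$ satisfies (i) for all large $|\lambda|$. Breaking is also generic in low norms. Let $\mathcal U$ be the set of $\phi\in H^2$ that satisfy (ii) with strict inequality. It is relatively open for the $L^2$ norm, because $\sup_x[\phi(x)-\phi(x+h)]$ is lower semicontinuous for that norm. It is dense for the $H^\sigma$ norm if $0\le\sigma<\frac32-s$. Indeed, take $\psi\in C_c^\infty$ with $\psi(0)=1$, $\psi(1)=0$, and $\max\{0,\sigma-\frac12\}<\theta<1-s$. Then $\phi+h^\theta\psi(\cdot/h)$ tends to $\phi$ in $H^\sigma$ as $h\to0$, and it drops by $h^\theta+O(h)$ between $0$ and $h$, so it lies in $\mathcal U$ for small $h$.
\end{remark}

For the Whitham equation we need the following facts, proved by Ehrnstr\"om and Wahl\'en \cite[Section 2]{EW}.

\begin{lemma}\label{le:EW}
The function $K(y)-(2\pi|y|)^{-1/2}$ is smooth on $\R$, and for each $j\ge0$ one has $|K^{(j)}(y)|=O(e^{-|y|})$ as $|y|\to\infty$.
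\end{lemma}

\begin{theorem}[Whitham equation]\label{th:W}
For each $\psi\in H^2(\R)\setminus\{0\}$ there is $C_\psi>0$ with the following property. If
\[
\phi(x)=a\,\psi(x/\ell),\qquad \ell>0,\qquad a\ge C_\psi\min\{1,\sqrt\ell\},
\]
then wave breaking occurs for \eqref{Whit} at a time $T\le C_\psi\ell/a$.
\end{theorem}

Thus a sufficiently high wave breaks, however long it is. For these data and large $\ell$, the criteria of \cite{SW} and \cite{BNR} require $a\gtrsim\ell$ and $a\gtrsim\sqrt\ell$ respectively.

For the Burgers-Hilbert equation, the conditions in \cite[Theorem 2.1]{SW} and \cite{FN} compare the slope with the square root of Sobolev norms of $\phi$. Any positive power is enough to force breaking.

\begin{theorem}[Burgers-Hilbert equation]\label{th:BH}
For each $\gamma>0$ there is $C_\gamma>0$ such that, if $\phi\in H^2(\R)$ and
\[
-\inf_\R\phi'\ge C_\gamma\big(1+\|\phi\|_{H^2}^\gamma\big),
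\]
then wave breaking occurs for \eqref{BH} at a time $T\le C_\gamma(-\inf_\R\phi')^{-1}$.
\end{theorem}

The result on weak solutions is stated in Section \ref{sec:weak}.

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

For later use we allow a viscosity $\nu\ge0$ and a source. Let $u\in C([0,\tau];H^2)\cap C^1([0,\tau];L^2)$ satisfy
\begin{equation}\label{gen}
\partial_tu+u\partial_xu+\cL u=\nu\partial_x^2u+f,\qquad \|u(t)\|_{L^2}\le E,
\end{equation}
where $f(t,\cdot)$ is bounded and Lipschitz. No constant below depends on $\nu$ or $\tau$.

Our two weights are
\[
\mu(y)=\min\big\{|y|^{-s},|y|^{-1-p}\big\},\qquad
\widetilde\mu=\mu\,\mathbf 1_{[-1,1]},\qquad\text{where } p=2+\frac{3s}2.
\]
If $\rho\ge0$ is even and bounded by a multiple of $\mu$, we set
\begin{equation}\label{weights}
\begin{gathered}
w_\rho(y)=\sgn(y)\int_{|y|}^\infty\rho(z)\,\diff z,\qquad
W_\rho(y)=\int_{|y|}^\infty w_\rho(z)\,\diff z,\\
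g_\rho(y)=\int_\R\rho(z)\,[k(y)-k(y-z)]\,\diff z.
\end{gathered}
\end{equation}
Then $w_\rho$ is odd, $W_\rho\ge0$ is even, $W_\rho'=-w_\rho$ and $w_\rho'=\|\rho\|_{L^1}\delta_0-\rho$. For $\rho\le\mu$ we have
\begin{equation}\label{decay}
|w_\rho(y)|\le C(1+|y|)^{-p},\qquad W_\rho(y)\le C(1+|y|)^{1-p}.
\end{equation}

\begin{proposition}\label{prop}
Assume \eqref{K} and \eqref{gen}. Let $h>0$ satisfy $h^{2s}\|\partial_xf\|_{L^\infty_{t,x}}\le A$. Then, for $0<t\le\tau$ and $x\in\R$, the estimate \eqref{Ol} holds, and
\begin{equation}\label{avg}
\int_\R W_\mu(y)\,\partial_xu(t,x+hy)\,\diff y\le C\Big(\frac1t+h^{-s}\Big).
\end{equation}
\end{proposition}

\begin{proof}
In Steps 1--3 we work at unit scale and assume $|\partial_xf|\le A$.

\medskip
\emph{Step 1: the averaged slope.} Write
\[
\cD=\partial_t+u(t,x)\partial_x-\nu\partial_x^2,\qquad d(y)=u(t,x+y)-u(t,x),
\]
and define
\[
J_\rho(t,x)=\int_\R w_\rho(y)u(t,x+y)\,\diff y,\qquad
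Q_\rho(t,x)=\int_\R\rho(y)d(y)^2\,\diff y.
\]
Since $w_\rho$ is odd and equals $-W_\rho'$,
\begin{equation}\label{J}
J_\rho=\int_\R w_\rho(y)d(y)\,\diff y=\int_\R W_\rho(y)\partial_xu(t,x+y)\,\diff y.
\end{equation}
Since $w_\rho\in L^2$, the functions $J_\rho$, $\partial_tJ_\rho$, $\partial_xJ_\rho$, $\partial_x^2J_\rho$ are continuous and tend to zero as $|x|\to\infty$, uniformly in $t$.

We now repeat the computation of \cite[Section 3]{CCG} with our weights. As $d(0)=0$, the quadratic terms in $\cD J_\rho$ add up to
\[
-\int_\R w_\rho(y)d(y)d'(y)\,\diff y=-\frac12Q_\rho.
\]
The dispersive term is given by Lemma \ref{le:g}. Hence
\begin{equation}\label{id}
\cD J_\rho=-\frac12Q_\rho+\int_\R g_\rho(y)d(y)\,\diff y+\int_\R W_\rho(y)\partial_xf(t,x+y)\,\diff y.
\end{equation}

\medskip
\emph{Step 2: two differential inequalities.} Put $J=J_\mu$, $Q=Q_\mu$ and $\widetilde J=J_{\widetilde\mu}$. The function $w_\mu^2/\mu$ is integrable because $p>2$, and $w_{\widetilde\mu}$ is bounded and supported in $[-1,1]$, where $\widetilde\mu\ge1$. So \eqref{J} and the Cauchy-Schwarz inequality give
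\begin{equation}\label{CS}
J^2\le CQ,\qquad \widetilde J^{\,2}\le CQ_{\widetilde\mu}.
\end{equation}
Let $\rho$ be $\mu$ or $\widetilde\mu$. By Lemma \ref{le:g}, $g_\rho^2/\mu$ is at most $C|y|^{-s}$ for $|y|\le1$, and at most $C|y|^{p-3-2s}=C|y|^{-1-s/2}$ for $|y|\ge1$. It is integrable since $0<s<1$, and therefore $|\int g_\rho d\,\diff y|\le C\sqrt Q$. From \eqref{id} we obtain
\begin{align}
\cD J&\le-\tfrac14Q+C,\label{DJ}\\
\cD\widetilde J&\le-c\widetilde J^{\,2}+C_1\sqrt Q+C.\label{DJt}
\end{align}
By \eqref{CS}, \eqref{DJ} and the comparison principle of Lemma \ref{le:max},
\begin{equation}\label{Jbound}
J\le C(1+t^{-1}).
\end{equation}

\medskip
\emph{Step 3: the logarithmic correction.} To absorb the term $C_1\sqrt Q$ in \eqref{DJt}, define
\[
\chi(r)=\begin{cases}-\log(1-r),&r\le0,\\ 2r-\log(1+r),&r\ge0.\end{cases}
\]
This is a $C^2$ function with $\chi''(r)=(1+|r|)^{-2}$, and
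\[
-\log(1+|r|)\le\chi(r)\le2r_+,\qquad
\frac1{1+|r|}\le\chi'(r)\le2,\qquad \chi'\ge1\ \text{ on }[0,\infty).
\]
By convexity and \eqref{DJ},
\[
\cD\chi(J)=\chi'(J)\cD J-\nu\chi''(J)(\partial_xJ)^2\le-\tfrac14\chi'(J)Q+C.
\]
From \eqref{CS} we get two lower bounds:
\[
\chi'(J)Q\ge\frac Q{1+C\sqrt Q}\ge c_1\big(\sqrt Q-1\big),\qquad \chi'(J)Q\ge cJ_+^2.
\]
Taking their average, we find
\[
\cD\chi(J)\le-\frac{c_1}8\sqrt Q-cJ_+^2+C.
\]
Let $\beta=8C_1/c_1$ and $\Phi=\widetilde J+\beta\chi(J)$. The terms in $\sqrt Q$ cancel in $\cD\Phi$, and $\Phi_+\le|\widetilde J|+2\beta J_+$. Thus
\[
\cD\Phi\le-c\big(\widetilde J^{\,2}+J_+^2\big)+C\le-c'\Phi_+^2+C.
\]
Lemma \ref{le:max} gives $\Phi\le C(1+t^{-1})$. Since $|J|\le\|w_\mu\|_{L^2}E$, we conclude that
\begin{equation}\label{Jtbound}
\widetilde J\le\Phi+\beta\log(1+|J|)\le C\big(t^{-1}+\log(2+E)\big).
\end{equation}

\medskip
\emph{Step 4: scaling.} Let $0<r\le h$. The function $r^{s-1}u(r^st,rx)$ satisfies \eqref{gen} with $k$, $\nu$, $f$, $E$ replaced by
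\[
r^sk(ry),\qquad r^{s-2}\nu,\qquad r^{2s-1}f(r^st,rx),\qquad r^{s-\frac32}E.
\]
The new kernel obeys \eqref{K} with the same $A$, and the slope of the new source is at most $A$. We may therefore apply \eqref{Jbound} and \eqref{Jtbound} to it. In view of \eqref{J}, the first bound with $r=h$ is \eqref{avg}, and the second reads
\[
\int_{-1}^1W_{\widetilde\mu}(y)\,\partial_xu(t,x+ry)\,\diff y\le
\lambda(r):=C\Big(\frac1t+r^{-s}\log\big(2+Er^{s-\frac32}\big)\Big).
\]
Lemma \ref{le:cover} now yields $u(t,x+h)-u(t,x)\le C\int_0^h\lambda(r)\,\diff r$. This gives \eqref{Ol}, because $s<1$ and
\[
\log\big(2+Er^{s-\frac32}\big)\le\log\big(2+Eh^{s-\frac32}\big)+\tfrac32\log(h/r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume $E>0$. Proposition \ref{prop} with $\nu=0$ and $f=0$ gives \eqref{Ol}. Let $h_*=E^{2/(3-2s)}$. For $0<r\le h\le h_*$, \eqref{Ol} implies
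\[
u(t,x+r)-u(t,x)\le C\Big(\frac rt+r^{1-s}\log\big(2+(h_*/r)^{\frac32-s}\big)\Big)\le C\Big(\frac ht+h_*^{1-s}\Big).
\]
We bound $u(t,x)$ from above by comparing it with its mean on $[x-h,x]$, and from below by comparing it with its mean on $[x,x+h]$. Both means are at most $Eh^{-1/2}$ in absolute value, so
\begin{equation}\label{mean}
|u(t,x)|\le Eh^{-\frac12}+C\Big(\frac ht+h_*^{1-s}\Big).
\end{equation}
Take $h=\min\{h_*,(Et)^{2/3}\}$. Since $Eh_*^{-1/2}=h_*^{1-s}=E^{\frac{2-2s}{3-2s}}$, this proves \eqref{height}.

If $T<\infty$, then $u$ is bounded on $[0,T/2]$ by continuity in $H^2$, and on $[T/2,T)$ by \eqref{height}. Together with \eqref{cont}, this gives \eqref{def}.
\end{proof}

\section{Proof of Theorem \ref{th:crit}}\label{sec:crit}

\begin{proof}[Proof of Theorem \ref{th:crit}]
Let $0<\tau<T$. Because $k$ is even,
\begin{equation}\label{rev}
v(t,x)=u(\tau-t,-x),\qquad 0\le t\le\tau,
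\end{equation}
solves the same equation as $u$, and $v(\tau,x)=\phi(-x)$. We apply \eqref{height}, \eqref{Ol} and \eqref{avg} to $v$ at time $\tau$ and let $\tau\to T$. With the convention $1/\infty=0$, we obtain for all $x\in\R$ and $h>0$
\begin{align}
\|\phi\|_{L^\infty}&\le C\big(E^{\frac23}T^{-\frac13}+E^{\frac{2-2s}{3-2s}}\big),\label{r1}\\
\phi(x)-\phi(x+h)&\le C\big(hT^{-1}+h^{1-s}\log(2+Eh^{s-\frac32})\big),\label{r2}\\
-\int_\R W_\mu(y)\phi'(x+hy)\,\diff y&\le C\big(T^{-1}+h^{-s}\big).\label{r3}
\end{align}
By \eqref{decay} and $p>2+s$, the function $|y|^sW_\mu(y)$ is integrable. If $|\phi'|_{C^{0,s}}<\infty$, then \eqref{r3} gives
\[
-\phi'(x)\,\|W_\mu\|_{L^1}\le C\big(T^{-1}+h^{-s}+h^s|\phi'|_{C^{0,s}}\big).
\]
Optimizing in $h$, we get
\begin{equation}\label{r4}
-\inf_\R\phi'\le C\big(T^{-1}+|\phi'|_{C^{0,s}}^{1/2}\big).
\end{equation}
For $C_0$ large, condition (i), (ii) or (iii) makes the last term of \eqref{r1}, \eqref{r2} or \eqref{r4}, respectively, at most half of the left-hand side. The stated bound on $T$ follows, and Theorem \ref{th:main} shows that the singularity is a wave breaking.
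\end{proof}

\section{Proof of Theorem \ref{th:time}}

\begin{proof}[Proof of Theorem \ref{th:time}]
We follow the solution by the interpolation argument of \cite{SW}, in the form given to it in \cite{BNR}, until its slope has grown by a large factor. Theorem \ref{th:crit}(iii) then bounds the remaining time.

Put $m_0=m(0)>0$, $M(t)=\sup_x\partial_xu(t,x)$ and
\[
N(t)=\|\partial_xu(t)\|_{L^\infty}^{1-\frac{2s}3}\|\partial_x^3u(t)\|_{L^2}^{\frac{2s}3}.
\]
Using $|v(x-y)-v(x)|\le\min\{2\|v\|_{L^\infty},|y|\|v'\|_{L^\infty}\}$ in \eqref{L}, we see that
\[
\|\cL v\|_{L^\infty}+|v|_{C^{0,s}}\le C\|v\|_{L^\infty}^{1-s}\|v'\|_{L^\infty}^s.
\]
With the Gagliardo-Nirenberg inequality $\|v'\|_{L^\infty}\le C\|v\|_{L^\infty}^{1/3}\|v''\|_{L^2}^{2/3}$, this gives
\begin{equation}\label{N}
\|\cL\partial_xu(t)\|_{L^\infty}+|\partial_xu(t)|_{C^{0,s}}\le C_2N(t).
\end{equation}
As $u\in C^1([0,T);H^2)$, the extrema of $\partial_xu$ are locally Lipschitz in $t$, and for almost every $t$ their derivatives equal $\partial_t\partial_xu$ at a point where they are attained \cite[Theorem 2.1]{CE}. At such a point $\partial_x^2u=0$. Hence, almost everywhere,
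\begin{equation}\label{ode}
|m'-m^2|\le C_2N,\qquad M'\le C_2N.
\end{equation}

Since $1+\frac{5s}3<1+\kappa$, we can fix $\epsilon_0\in(0,\frac14)$ such that
\begin{equation}\label{eps}
C_0\epsilon_0<1,\qquad 1-\frac{2s}3+\frac{7s}{3(1-\epsilon_0)}\le1+\kappa.
\end{equation}
Set $C_*=2C_2\epsilon_0^{-\kappa}$ and $\epsilon=\epsilon_0\delta$. Then \eqref{hyp} says that $C_2N(0)\le\frac12\epsilon^\kappa m_0^2$.

Let $t_1\in(0,T]$ be maximal such that $C_2N\le\epsilon m^2$ on $[0,t_1)$. On this interval, \eqref{ode} gives
\begin{equation}\label{ric}
(1-\epsilon)m^2\le m'\le(1+\epsilon)m^2,\qquad M'\le m'.
\end{equation}
So $m$ increases, and
\[
\|\partial_xu\|_{L^\infty}\le\|\phi'\|_{L^\infty}+m-m_0\le\frac m{m_0}\|\phi'\|_{L^\infty}.
\]
By \eqref{energy} and the bound $m\le(1-\epsilon_0)^{-1}m'/m$, we also have
\[
\|\partial_x^3u\|_{L^2}\le\Big(\frac m{m_0}\Big)^{\frac7{2(1-\epsilon_0)}}\|\phi'''\|_{L^2}.
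\]
Thus $N\le N(0)(m/m_0)^{1+\kappa}$ by \eqref{eps}, and so
\begin{equation}\label{boot}
C_2N\le\frac\epsilon2\Big(\frac{\epsilon m}{m_0}\Big)^{\kappa-1}m^2\qquad\text{on }[0,t_1).
\end{equation}

We claim that $m(t_2)=m_0/\epsilon$ for some $t_2<t_1$. If not, $m<m_0/\epsilon$ on $[0,t_1)$. Then $t_1<\infty$ by \eqref{ric}, and $t_1<T$ by \eqref{cont}. But \eqref{boot} gives $C_2N(t_1)\le\frac\epsilon2m(t_1)^2$, which contradicts the maximality of $t_1$.

Dividing \eqref{ric} by $m^2$ and integrating over $[0,t_2]$, we find
\[
\frac{1-\epsilon}{1+\epsilon}\le m_0t_2\le1.
\]
By \eqref{N} and \eqref{eps}, $C_0|\partial_xu(t_2)|_{C^{0,s}}\le C_0\epsilon\,m(t_2)^2\le m(t_2)^2$. Theorem \ref{th:crit}(iii), applied to the datum $u(t_2)$, shows that wave breaking occurs and that $T-t_2\le C_0\epsilon/m_0$. Consequently
\[
\frac1{1+\delta}\le1-\frac\delta2<1-2\epsilon\le m_0T\le1+C_0\epsilon<1+\delta.
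\]
Finally, if $\kappa=1$, then \eqref{boot} forces $t_1=T$. In that case $m$ is increasing on $[0,T)$, and it tends to infinity by \eqref{cont}.
\end{proof}

\section{Proof of Theorem \ref{th:W}}

\begin{proof}[Proof of Theorem \ref{th:W}]
Here $k=K$ and $s=\frac12$. For long waves we use a weight with two scales, that of the kernel and that of the wave:
\[
\rho(y)=\mu(y)+h^{-1}\mu(y/h),\qquad h\ge1.
\]
It is bounded by a multiple of $\mu$, so \eqref{id} holds, with $\nu=0$ and $f=0$. The constants $c,C$ below do not depend on $h$.

The weight $\rho$ is nonincreasing in $|y|$, has mass $2\|\mu\|_{L^1}$, and satisfies $\rho(y/2)\le2^{1+p}\rho(y)$. One of $|z|$ and $|y-z|$ is always at least $|y|/2$, so
\[
(\rho*\rho)(y)\le2\|\rho\|_{L^1}\rho(y/2)\le C\rho(y).
\]
By Lemma \ref{le:EW}, $|K|\le C\mu\le C\rho$. It follows that $|g_\rho|\le C\rho$, and hence $|\int g_\rho d\,\diff y|\le C\sqrt{Q_\rho}$. Next, $w_\rho(y)=w_\mu(y)+w_\mu(y/h)$, which gives
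\[
\int_\R\frac{w_\rho^2}\rho\,\diff y\le2(1+h^2)\int_\R\frac{w_\mu^2}\mu\,\diff y,
\qquad J_\rho^2\le Ch^2Q_\rho.
\]
Therefore $\cD J_\rho\le-ch^{-2}J_\rho^2+C$, and Lemma \ref{le:max} yields $J_\rho\le C(h^2/t+h)$. Applying this to the reversed solution \eqref{rev}, we get
\begin{equation}\label{long}
-\int_\R\big[w_\mu(y)+w_\mu(y/h)\big]\phi(x+y)\,\diff y\le C\Big(\frac{h^2}T+h\Big),
\qquad x\in\R,\ h\ge1.
\end{equation}

Choose $x_0$ with $\psi'(x_0)<0$. By dominated convergence, there is $r\in(0,1]$ such that
\[
b:=-\int_\R w_\mu(z)\psi(x_0+rz)\,\diff z=-r\int_\R W_\mu(z)\psi'(x_0+rz)\,\diff z>0.
\]
Let $\ell_0=r^{-1}\max\{1,2b^{-1}\|w_\mu\|_{L^1}\|\psi\|_{L^\infty}\}$.

If $\ell\ge\ell_0$, take $x=\ell x_0$ and $h=r\ell$ in \eqref{long}. The left-hand side is at least
\[
abh-a\|w_\mu\|_{L^1}\|\psi\|_{L^\infty}\ge\tfrac12abh.
\]
Hence $\frac12ab\le C(\ell/T+1)$, and $T\le4C\ell/(ab)$ as soon as $a\ge4C/b$.

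If $\ell<\ell_0$, we use Theorem \ref{th:crit}(i) with $E=a\sqrt\ell\,\|\psi\|_{L^2}$. It shows that
\[
a\ge C_0^2\frac{\|\psi\|_{L^2}}{\|\psi\|_{L^\infty}^2}\sqrt\ell
\quad\Longrightarrow\quad
T\le C_0\frac{\|\psi\|_{L^2}^2}{\|\psi\|_{L^\infty}^3}\,\frac\ell a,
\]
and in this case $\sqrt\ell\le\sqrt{\ell_0}\min\{1,\sqrt\ell\}$. In both cases, Theorem \ref{th:main} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th:BH}}

\begin{proof}[Proof of Theorem \ref{th:BH}]
Fix $s\in(0,\frac12)$ with $16s/3\le\gamma$. Let $\zeta\in C_c^\infty(\R)$ be even and equal to $1$ on $[-1,1]$, and set
\[
k(y)=-\frac1\pi\zeta(y)\log|y|,\qquad b(y)=k'(y)+\frac1{\pi y}.
\]
Then $b\in H^1(\R)$, and $k$ satisfies \eqref{K} for some $A=A(s)\ge\|b'\|_{L^2}$. Since $\cL u=b*u-\cH u$, a solution of \eqref{BH} satisfies \eqref{gen} with $\nu=0$ and $f=b*u$.

Suppose first that $E=1$. Then $|\partial_xf|\le A$, so Proposition \ref{prop} applies for $h\le1$ and gives
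\[
u(t,x+h)-u(t,x)\le Ch\big(t^{-1}+h^{-2s}\big).
\]
For $h>1$, we cut $[x,x+h]$ into intervals of length between $\frac12$ and $1$ and obtain the bound $Ch(t^{-1}+1)$. For general $E>0$, the function $E^{-2/3}u(t,E^{2/3}x)$ solves \eqref{BH} and has unit $L^2$ norm. Hence, for all $h>0$,
\begin{equation}\label{OlBH}
\frac{u(t,x+h)-u(t,x)}h\le C\Big(\frac1t+1+\big(E^{\frac23}/h\big)^{2s}\Big).
\end{equation}
Comparing $u$ with its means on unit intervals, as in \eqref{mean}, we see that $u$ stays bounded as $t\to T-$. By \eqref{cont}, it remains only to bound $T$.

The reversal \eqref{rev} preserves \eqref{BH}. So $[\phi(x)-\phi(x+h)]/h$ is at most the right-hand side of \eqref{OlBH} with $t=T$. Take for $x$ a minimum point of $\phi'$, and $h=\|\phi''\|_{L^2}^{-2}$. By the Cauchy-Schwarz inequality, $\phi'\le\inf\phi'+1$ on $[x,x+h]$. Since $E^{2/3}/h\le\|\phi\|_{H^2}^{8/3}$, we get
\[
-\inf_\R\phi'\le C\big(T^{-1}+1+\|\phi\|_{H^2}^{\gamma}\big).
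\]
The theorem follows with $C_\gamma=2C$.
\end{proof}

\section{Global weak solutions}\label{sec:weak}

Global entropy solutions with $L^2$ data are known when the nonlocal term is bounded on $L^2$: see \cite{BN} for \eqref{BH}, and \cite{MX,FN}. The question for \eqref{fKdV} and \eqref{Whit} was raised in \cite[Section 8]{SW}. Since Proposition \ref{prop} is uniform in the viscosity, it yields global weak solutions that satisfy an Oleinik-type condition and the inequality for the entropy $u^2/2$.

We extend $\cL$ by duality to a map from $L^2$ to $H^{-1}$. For $\zeta\in C_c^\infty(\R)$ and $v\in L^2$, put
\[
B_\zeta(v)=\frac12\iint k'(x-z)\,[\zeta(x)-\zeta(z)]\,v(x)v(z)\,\diff x\,\diff z.
\]
The integral converges, since its kernel is $O(\min\{|x-z|^{-s},|x-z|^{-1-s}\})$. For $v\in H^1$, skew-symmetry gives $B_\zeta(v)=\frac12\int v\,[\zeta\cL v-\cL(\zeta v)]=\int\zeta v\cL v$.

\begin{theorem}\label{th:weak}
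Assume \eqref{K} and let $\phi\in L^2(\R)$. There is a weakly continuous map $u:[0,\infty)\to L^2(\R)$, with $u(0)=\phi$ and $\|u(t)\|_{L^2}\le E$, that solves $\partial_tu+\frac12\partial_x(u^2)+\cL u=0$ in the sense of distributions. For all $t,h>0$ it satisfies \eqref{height}, and \eqref{Ol} for almost every $x$. For every nonnegative $\zeta\in C_c^\infty((0,\infty)\times\R)$,
\begin{equation}\label{entropy}
\iint\Big(\frac{u^2}2\partial_t\zeta+\frac{u^3}3\partial_x\zeta\Big)\diff x\,\diff t\ge\int_0^\infty B_{\zeta(t)}(u(t))\,\diff t.
\end{equation}
If $\phi\in H^2(\R)$, then $u$ agrees with the classical solution on $[0,T)$.
\end{theorem}

\begin{proof}
For $0<\nu\le1$, let $u_\nu$ solve \eqref{gen} with $f=0$ and with a mollified datum $\phi_\nu$, where $\|\phi_\nu\|_{L^2}\le E$ and $\phi_\nu\to\phi$ in $L^2$. The usual energy estimates are
\[
\frac{\diff}{\diff t}\|u_\nu\|_{L^2}^2=-2\nu\|\partial_xu_\nu\|_{L^2}^2,\qquad
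\frac{\diff}{\diff t}\|u_\nu\|_{H^n}^2\le\frac{C(n)}\nu\|u_\nu\|_{L^\infty}^2\|u_\nu\|_{H^n}^2.
\]
The first bounds the integral of $\|u_\nu\|_{L^\infty}^2$ over bounded time intervals, and the second then shows that $u_\nu$ is global and smooth. By Proposition \ref{prop}, $u_\nu$ satisfies \eqref{Ol}, and hence \eqref{height}, uniformly in $\nu$.

The family $\partial_tu_\nu$ is bounded in $L^\infty(0,\infty;H^{-2})$. By the Arzel\`a-Ascoli theorem, along a sequence $\nu\to0$ we have $u_\nu(t)\rightharpoonup u(t)$ in $L^2$ for every $t\ge0$, with $u$ weakly continuous. Fix $t>0$ and let $\Omega(h)$ be the right-hand side of \eqref{Ol}. The identity $|a|=2a_+-a$ gives
\[
\int_{-R}^R|u_\nu(t,x+h)-u_\nu(t,x)|\,\diff x\le4R\,\Omega(h)+2h\|u_\nu(t)\|_{L^\infty},
\]
which tends to zero with $h$, uniformly in $\nu$. By the Kolmogorov-Riesz theorem and \eqref{height}, $u_\nu(t)\to u(t)$ in $L^q_{\mathrm{loc}}$ for every $q<\infty$. The bounds pass to the limit, and so does the equation, by dominated convergence in $t$.

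Multiplying the equation for $u_\nu$ by $\zeta u_\nu$, we obtain \eqref{entropy} for $u_\nu$ up to an error $O(\nu)$. The part of $B_\zeta(u_\nu)$ where $|x-z|>R$ is $O(R^{-s}E^2)$. The remaining part involves $u_\nu$ only on a compact set, so it converges. This proves \eqref{entropy}.

Finally, let $\phi\in H^2$ and let $U$ be the classical solution. Subtracting the two equations gives, on $[0,T)$,
\[
\frac{\diff}{\diff t}\|u_\nu-U\|_{L^2}^2\le\|\partial_xU\|_{L^\infty}\|u_\nu-U\|_{L^2}^2+\frac\nu2\|\partial_xU\|_{L^2}^2.
\]
Gronwall's inequality shows that $u=U$ there.
\end{proof}

\section{Final remarks}

For the fKdV equation, \eqref{Ol}, \eqref{height} and the criteria of Theorem \ref{th:crit} are invariant under the scaling of the equation. For the Whitham equation, the exponent $1-s=\frac12$ in \eqref{Ol} is the H\"older exponent of the highest traveling wave \cite{EW}. We do not know whether the logarithm can be removed.

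Our results show that wave breaking is stable for $-\frac13\le\alpha<0$, but they do not describe the singularity. That problem, posed in \cite{OP}, remains open. We also leave open whether the lower limit in \eqref{def} is always a limit, and whether the solutions of Theorem \ref{th:weak} are unique.

\section{Appendix}

We prove here the three lemmas used in Section \ref{sec:main}, with the notation of that section. The first is a variant of the kernel estimate in \cite[Section 3]{CCG}.

\begin{lemma}\label{le:g}
Assume \eqref{K}, and let $\rho$ be even with $0\le\rho\le B\mu$. Then
\begin{equation}\label{gbound}
|g_\rho(y)|\le CB\,|y|^{-s}(1+|y|)^{-2},
\end{equation}
and for every bounded Lipschitz function $v$,
\begin{equation}\label{dual}
-\int_\R w_\rho\,\cL v\,\diff y=\int_\R g_\rho(y)\,[v(y)-v(0)]\,\diff y.
\end{equation}
\end{lemma}

\begin{proof}
We may take $B=1$. Let $0<|y|\le2$. Where $|y-z|\ge|y|/2$, we have $|k(y-z)|\le C|y|^{-s}$. Elsewhere, $\mu(z)\le C|y|^{-s}$ and $|y-z|\le1$. Since $\mu\in L^1(\R)$ and $k\in L^1(-1,1)$, \eqref{gbound} follows.

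Let $|y|\ge2$. As $\rho$ is even, the first order term in the Taylor expansion of $k(y-z)$ integrates to zero over $|z|\le|y|/2$. This region therefore contributes at most $C|y|^{-s-2}\int z^2\mu\,\diff z$, and the integral is finite because $p>2$. The region $|z|>|y|/2$ contributes at most
\[
C|y|^{-s}\int_{|z|>|y|/2}\mu(z)\,\diff z+C|y|^{-1-p}\int_{|y-z|<|y|/2}|y-z|^{-s}\,\diff z\le C|y|^{-s-p}.
\]
This proves \eqref{gbound}.

The function $w_\rho$ is integrable and has bounded variation, so $\|w_\rho(\cdot-z)-w_\rho\|_{L^1}\le C\min\{1,|z|\}$. By Fubini's theorem and the oddness of $k'$, the function $\cL w_\rho$ defined by \eqref{L} is integrable, has mean zero, and satisfies $\int w_\rho\cL v=-\int v\cL w_\rho$. For $y\ne0$, the function $z\mapsto w_\rho(y-z)-w_\rho(y)$ is bounded, is $O(|z|)$ near $0$, and has derivative $\rho(y-z)-\|\rho\|_{L^1}\delta_y$. An integration by parts gives $\cL w_\rho(y)=g_\rho(y)$, and \eqref{dual} follows.
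\end{proof}

\begin{lemma}\label{le:max}
Let $\Phi$, $\partial_t\Phi$, $\partial_x\Phi$, $\partial_x^2\Phi$ be continuous on $[0,\tau]\times\R$, and let $\Phi\to0$ as $|x|\to\infty$, uniformly in $t$. If $\cD\Phi\le-a\Phi_+^2+b$ with constants $a,b>0$, then
\[
\Phi(t,x)\le z(t):=\frac1{at}+\sqrt{\frac ba},\qquad 0<t\le\tau.
\]
\end{lemma}

\begin{proof}
We have $z'>-az^2+b$, and $\sup_x\Phi<z$ for small $t$. If the conclusion fails, there is a first time $t_0>0$ at which $\sup_x\Phi=z$. This supremum is positive, so it is attained at some $x_0$. At $(t_0,x_0)$ we have $\partial_t\Phi\ge z'$, $\partial_x\Phi=0$ and $\partial_x^2\Phi\le0$. Hence $\cD\Phi\ge z'>-a\Phi_+^2+b$ there, a contradiction.
\end{proof}

\begin{lemma}\label{le:cover}
Let $v\in C^1(\R)$ be bounded, and let $\lambda\ge0$ be integrable on $(0,h]$. Suppose that
\[
S(x,r):=\int_{-1}^1W_{\widetilde\mu}(y)\,v'(x+ry)\,\diff y\le\lambda(r),\qquad x\in\R,\quad 0<r\le h.
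\]
Then $v(x+h)-v(x)\le C\int_0^h\lambda(r)\,\diff r$ for all $x\in\R$.
\end{lemma}

\begin{proof}
The function $V=W_{\widetilde\mu}$ is even, Lipschitz, positive on $(-1,1)$ and zero at $\pm1$. So the numbers
\[
\sigma_0=\int_{-1}^1\frac{V(y)}{1\pm y}\,\diff y=\int_0^1\frac{2V(y)}{1-y^2}\,\diff y,\qquad
\sigma_1=\int_0^1\frac{2yV(y)}{1-y^2}\,\diff y
\]
are finite, and $\sigma_1<\sigma_0$. Let $\omega=\sup\{v(b)-v(a):0\le b-a\le h\}$, which is finite.

Take $a=x-l$ and $b=x+l$ with $0\le l\le h/2$. Integrating first in $r$, we find
\begin{align*}
\int_0^lS(a+r,r)\,\diff r&=\int_{-1}^1\frac{V(y)}{1+y}\,[v(x+ly)-v(a)]\,\diff y,\\
\int_0^lS(b-r,r)\,\diff r&=\int_{-1}^1\frac{V(y)}{1-y}\,[v(b)-v(x+ly)]\,\diff y.
\end{align*}
Adding these identities gives
\begin{align*}
\sigma_0\,[v(b)-v(a)]&\le2\int_0^l\lambda(r)\,\diff r+\int_0^1\frac{2yV(y)}{1-y^2}\,[v(x+ly)-v(x-ly)]\,\diff y\\
&\le2\int_0^h\lambda(r)\,\diff r+\sigma_1\omega.
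\end{align*}
Taking the supremum over $x$ and $l$, we obtain $(\sigma_0-\sigma_1)\,\omega\le2\int_0^h\lambda(r)\,\diff r$.
\end{proof}

\end{document}
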